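\documentclass{article}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{On the optimal exponents for network decompositions\\ and sparse covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A network decomposition of diameter $D$ is a vertex colouring in which every monochromatic component has diameter at most $D$. A sparse cover of diameter $D$ is a family of sets of diameter at most $D$ such that every ball of radius one lies in one of them. By classical results of Linial and Saks and of Awerbuch and Peleg, every $n$-vertex graph has a decomposition with about $n^{2/D}$ colours, and a cover in which each vertex lies in about $n^{4/D}$ sets. The known lower bounds match these only up to a constant factor in the exponent. In this note we determine both exponents for every fixed $D$. Up to logarithmic factors, the answers are $n^{1/(\lfloor D/2\rfloor+1)}$ and $n^{1/(\lfloor D/4\rfloor+1)}$. Moreover, the constants $2$ and $4$ remain optimal for all growing $D=o(\log n/\log\log n)$. The lower bounds are unconditional, and make no use of graphs of high girth.
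\end{abstract}

\section{Introduction}

A \emph{network decomposition} of diameter $D$ of a graph $G$ is a colouring of its vertices, not necessarily proper, such that any two vertices in the same monochromatic component are at distance at most $D$ in $G$. We write $\chi_D(n)$ for the least number of colours that suffices for all graphs on $n$ vertices. One may view such a colouring as a schedule for a distributed computation: the colours take turns, and in each turn all components of the current colour work in parallel, each communicating over a distance of at most $D$.

The second object of this note is defined for graphs whose edges may have positive lengths. Let $B(v)$ denote the ball of radius one around $v$, which in an unweighted graph is the closed neighbourhood of $v$. A \emph{cover} of diameter $D\geq2$ is a family of vertex sets, called clusters, each of diameter at most $D$, such that every ball $B(v)$ is contained in some cluster. Its \emph{overlap} is the largest number of clusters sharing a vertex, and $\tau_D(n)$ is the least overlap that can be achieved in all graphs on $n$ vertices. By rescaling, the same bound then applies to covering balls of any radius $\rho$ by clusters of diameter $D\rho$. Diameters are always measured in $G$ (these are often called weak diameters), and $D$ need not be an integer.

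Network decompositions were introduced by Awerbuch, Goldberg, Luby and Plotkin \cite{AGLP89}, and sparse covers by Awerbuch and Peleg \cite{AP90}. Both have become standard tools, with applications to distributed derandomization \cite{RG20}, routing \cite{AP90} and universal Steiner trees \cite{JLNRS05}. Linial and Saks \cite{LS93} proved that $\chi_{2k-2}(n)\leq 2n^{1/k}\log n$. Elkin and Neiman \cite[Theorem 2]{EN16}, using balls with random radii, obtained the bound in the form
\begin{equation}\label{eq:EN}
\chi_{2k-2}(n)\leq 4k(6n)^{1/k}\qquad\text{for integers } 1\leq k\leq \ln n.
\end{equation}
For covers, Awerbuch and Peleg \cite{AP90} proved that $\tau_{4k-2}(n)\leq 2kn^{1/k}$. We refer to Filtser \cite{Filtser} for an overview of later work.

All of these bounds come from growing balls. To see how the constants arise, recall how one colour class is built in the simplest version of the argument.

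\medskip
\begin{algorithm}[H]\label{algo:1}
\SetAlgoLined
\KwData{$G=(V,E)$ on $n$ vertices, integer $k\geq1$}
$W\leftarrow V$\;
\While{$\exists$ a vertex $v\in W$}{
    Let $A_r$ denote the ball of radius $r$ around $v$ in $G[W]$\;
    Find the least $r\geq 0$ with $|A_{r+1}|\leq n^{1/k}|A_r|$\;
    Colour $A_r$, and set $W\leftarrow W\setminus A_{r+1}$\;
}
\caption{Ball growing}
\end{algorithm}
\medskip

At least an $n^{-1/k}$ fraction of the vertices are coloured, and no radius exceeds $k-1$, since a ball cannot outgrow the graph. What the argument controls is thus the radius of a component. The bound $2k-2$ on the diameter is just the triangle inequality. For covers a second factor of two is lost, as two balls of radius one can meet when their centres are at distance two.

The known lower bounds do not account for these factors. Linial and Saks \cite{LS93} used topological arguments to show that their trade-off is nearly best possible. For fixed integers $D$, the largest exponent that we know how to extract from the literature is $1/(D+1)$. Indeed, Alon and Ben-Eliezer \cite{AB16} constructed graphs in which every subgraph of radius at most $D$ is $3$-colourable but whose chromatic number is $n^{1/(D+1)}$ up to logarithmic factors, and such graphs need a third as many colours in any decomposition of diameter $D$. For covers, Filtser \cite{Filtser} proved that $\tau_D(n)\geq n^{\Omega(1/D)}$. The usual girth argument, which observes that clusters induce forests when the girth exceeds $2D+1$, gives $\tau_D(n)=\Omega(n^{1/D})$ if one assumes the girth conjecture of Erd\H{o}s. So the exponents have been open by a factor of about two for decompositions, and about four for covers.

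In this note we close both gaps. Our first result is that the exponent of Linial and Saks cannot be improved for any diameter.

\begin{theorem}\label{thm:decomp}
For all integers $n\geq2$ and $k\geq1$, and all $0\leq D<2k$,
$$\chi_D(n)\geq \frac{n^{1/k}}{250\,k\ln^2 n}.$$
\end{theorem}

Together with \eqref{eq:EN}, this shows that for every fixed $D$ the function $\chi_D(n)$ equals $n^{1/(\lfloor D/2\rfloor+1)}$ up to a factor $O(\log^2 n)$. The proof is given in Section \ref{sec:product}.

Our main result is the corresponding statement for covers. Here both bounds need attention, as it turns out that the diameter $4k-2$ of Awerbuch and Peleg can be lowered to $4k-4$, and no further.

\begin{theorem}\label{thm:cover}
For all integers $n\geq 2$ and $k\geq2$, and all $4k-4\leq D<4k$,
$$\frac{n^{1/k}}{42\,k\,2^{k^2}\ln n}\leq \tau_D(n)\leq 4k\,n^{1/k}.$$
The same bounds hold for $k=1$ and $2\leq D<4$.
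\end{theorem}

We prove the lower bound in Section \ref{sec:cliques} and the upper bound in Section \ref{sec:upper}. The lower bound is attained by unweighted graphs, and the upper bound holds even if distances are measured inside the clusters. Hence the exponent $1/(\lfloor D/4\rfloor+1)$ is the same for weighted and unweighted graphs, and for weak and strong diameter.

The theorem also determines the exponent for the sparse partitions of Jia, Lin, Noubir, Rajaraman and Sundaram \cite{JLNRS05}. Let $\psi_D(n)$ be the least number such that every graph on $n$ vertices can be partitioned into sets of diameter at most $D$, with each ball $B(v)$ meeting at most $\psi_D(n)$ parts.

\begin{corollary}\label{cor:partition}
For $k\geq 2$ and $4k-6\leq D<4k-2$, the bounds of Theorem \ref{thm:cover} hold for $\psi_D(n)$.
\end{corollary}
\begin{proof}
For a set of vertices $K$, write $B(K)=\bigcup_{v\in K}B(v)$, so that $B(y)$ meets $K$ if and only if $y\in B(K)$. As observed in \cite{Filtser}, replacing each part $K$ of a partition by $B(K)$ gives a cover. This increases diameters by at most $2$, and the overlap of the cover is the largest number of parts met by a ball $B(y)$. Thus $\psi_D(n)\geq\tau_{D+2}(n)$, which gives the lower bound. The upper bound is part of Proposition \ref{prop:upper} below.
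\end{proof}

Finally, we let the diameter grow with $n$. The factor $2^{k^2}$ in Theorem \ref{thm:cover} then becomes too large, but it can be removed by giving up an arbitrarily small fraction of the diameter.

\begin{theorem}\label{thm:growing}
If $D=D(n)$ tends to infinity and $D=o(\log n/\log\log n)$, then
$$\chi_D(n)=n^{(2+o(1))/D}\qquad\text{and}\qquad \tau_D(n)=n^{(4+o(1))/D}.$$
\end{theorem}

The idea behind the lower bounds is short. In the Hamming graph $[q]^k$, a set that is spread out in every coordinate contains two points at distance $k$. We delete edges, or vertices, according to a random graph on the symbols. Random graphs have no large homogeneous sets, so a large set of words still contains many adjacent pairs wherever it did before, while a spread out set now contains a pair for which almost every symbol has to be changed twice. We use Erd\H{o}s's counting argument for Ramsey graphs \cite{Erdos47} to find such pairs, and the maximal disjoint family argument from the sunflower lemma of Erd\H{o}s and Rado \cite{ER60} to describe the sets that are not spread out.

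\begin{remark}
Our graphs are not required to be connected, and vertices in different components are at infinite distance. Adding isolated vertices shows that $\chi_D(n)$ and $\tau_D(n)$ are non-decreasing in $n$, so it is enough to construct examples on at most $n$ vertices.
\end{remark}

\section{Products of Ramsey graphs}\label{sec:product}

Fix integers $k\geq1$ and $q\geq2$, and put $m=\lceil 8k\ln q\rceil+1$. Note that $5k<m\leq 11k\ln q$. We call two points of $[q]^k$ \emph{disjoint} if they differ in every coordinate.

\begin{lemma}\label{lem:ramsey}
There are graphs $H_1,\dots,H_k$ on the vertex set $[q]$ with the following properties.
\begin{enumerate}
\item No $H_i$ has an independent set of size $m$.
\item Among any $m$ pairwise disjoint points of $[q]^k$ there are two, $x$ and $y$, such that $x_iy_i\notin E(H_i)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the $H_i$ be independent random graphs with edge probability $p=1/(k+1)$. Since $p(m-1)/2\geq2\ln q$, the first property fails with probability at most
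$$k\,q^m e^{-pm(m-1)/2}\leq k\,q^{-m}<\tfrac12.$$

Now fix $m$ pairwise disjoint points. Each pair $x,y$ of them satisfies $x_iy_i\notin E(H_i)$ for all $i$ with probability $(1-p)^k\geq1/e$. By disjointness, different pairs involve different potential edges, so these $\binom m2$ events are independent. There are at most $q^{km}$ choices for the points, and therefore the second property fails with probability at most
$$q^{km}e^{-m(m-1)/(2e)}\leq q^{km(1-4/e)}<\tfrac12.$$
Hence some outcome has both properties.
\end{proof}

Let $G$ be the Cartesian product of $H_1,\dots,H_k$. That is, $G$ has vertex set $[q]^k$, and $x$ is adjacent to $y$ if they differ in exactly one coordinate $i$ and $x_iy_i\in E(H_i)$. Distances in $G$ are sums of distances in the factors, so the pair provided by the second property is at distance at least $2k$.

\begin{lemma}\label{lem:class}
If $S\subseteq[q]^k$ and every component of $G[S]$ has diameter less than $2k$ in $G$, then $|S|\leq km^2q^{k-1}$.
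\end{lemma}
\begin{proof}
For each component $C$ of $G[S]$, choose a maximal set $M_C\subseteq C$ of pairwise disjoint points. As $C$ contains no pair at distance $2k$ or more, we have $|M_C|<m$. By maximality, each $x\in C$ agrees with some point of $M_C$ in some coordinate. Choose one such coordinate and call it the \emph{type} of $x$.

Consider a line $L$ in direction $i$, that is, a set of $q$ points that agree outside coordinate $i$. It induces a copy of $H_i$. Taking one point of $L$ from each component that meets $L$ gives an independent set, so $L$ meets fewer than $m$ components. Each such component $C$ has fewer than $m$ points of type $i$ on $L$, because their $i$th coordinates are distinct and all occur as $i$th coordinates in $M_C$. Thus $L$ contains at most $m^2$ points of $S$ of type $i$. Summing over the $q^{k-1}$ lines in each of the $k$ directions gives the claim.
\end{proof}

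\begin{proof}[Proof of Theorem \ref{thm:decomp}]
If $n^{1/k}<2$, the stated bound is less than one. Otherwise let $q=\lfloor n^{1/k}\rfloor\geq n^{1/k}/2$, so that $G$ has at most $n$ vertices and $m\leq11\ln n$. Lemma \ref{lem:class} applies to every colour class of a decomposition of diameter less than $2k$. Consequently, the number of colours is at least
$$\frac{q}{km^2}\geq\frac{n^{1/k}}{242\,k\ln^2n}.\qedhere$$
\end{proof}

\section{Walking between cliques in a random graph}\label{sec:cliques}

For covers we would like to represent each line of $[q]^k$ by a new vertex, adjacent to all points on the line. This doubles all distances, and creates vertices that are likely to lie in many clusters. However, any two points on a line are then at distance two, so there is no longer a place for the graphs $H_i$. Instead we put a random graph \emph{between} the coordinates, and keep only the points that are cliques. For a suitable pair of cliques, a walk from one to the other must then get rid of the old symbols before it can pick up any of the new ones.

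Fix integers $k\geq1$, $q\geq2$ and $1\leq t\leq k$, and a number $0<p\leq\frac12$. For Theorem \ref{thm:cover} we only need $t=1$ and $p=\frac12$. Let $V_1,\dots,V_k$ be disjoint sets of size $q$, and let $R$ be the random $k$-partite graph in which two vertices from different parts are adjacent with probability $1-p$, independently of all other pairs. A \emph{transversal} is a set with exactly one vertex in each part. We call the cliques of size $k$ in $R$ \emph{facets} and the cliques of size $k-1$ \emph{ridges}, and denote their numbers by $F$ and $N$. (If $k=1$, the empty set is the only ridge.)

Two disjoint transversals $x$ and $y$ are \emph{distant} if there are no $t$-element sets $x'\subseteq x$ and $y'\subseteq y$ such that every vertex of $x'$ is adjacent to every vertex of $y'$. This event has the same probability $\pi>0$ for all disjoint $x$ and $y$. Put
$$m=\left\lceil\frac{4k\ln q}{\pi}\right\rceil+1\qquad\text{and}\qquad\lambda=\frac{(1-p)^{k-1}q}{2k},$$
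and note that $2k<m\leq 7k\ln q/\pi$.

\begin{lemma}\label{lem:R}
With positive probability, $F>\lambda N$ and any $m$ pairwise disjoint transversals include a distant pair.
\end{lemma}
\begin{proof}
We have $\mathbb{E}F=(1-p)^{\binom k2}q^k$ and $\mathbb{E}N=k(1-p)^{\binom{k-1}2}q^{k-1}$. Hence $Z=F-\lambda N$ has expectation $\mathbb{E}F/2$. As $Z\leq q^k$ always holds, it follows that
$$\Pr(Z>0)\geq\frac{\mathbb{E}Z}{q^k}=\frac12(1-p)^{\binom k2}\geq2^{-\binom k2-1}.$$

Whether $x$ and $y$ are distant depends only on the potential edges between $x$ and $y$. For $m$ fixed, pairwise disjoint transversals, these $\binom m2$ events are therefore independent. By a union bound, the second property fails with probability at most
$$q^{km}e^{-\pi m(m-1)/2}\leq q^{-km}<2^{-2k^2},$$
which is less than $\Pr(Z>0)$.
\end{proof}

Fix an outcome $R$ as in the lemma, and define an unweighted graph $G$ as follows. It has one vertex for each facet and one for each ridge, and a facet is adjacent to the $k$ ridges that it contains. In addition, each facet $x$ is adjacent to a leaf $x^*$ of its own. The number of vertices of $G$ is at most $2q^k+kq^{k-1}\leq(3q)^k$.

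\begin{lemma}\label{lem:far}
If $x$ and $y$ are distant facets, then $x^*$ and $y^*$ are at distance at least $4(k-t+1)$ in $G$.
\end{lemma}
\begin{proof}
A path from $x$ to $y$ alternates between facets and ridges. Let $x=\sigma_0,\sigma_1,\dots,\sigma_\ell=y$ be its facets, so that the path has length $2\ell$, and each $\sigma_{j+1}$ is obtained from $\sigma_j$ by replacing one vertex of $R$.

Let $a$ be the last index with $|\sigma_a\cap x|\geq t$. Since $x$ and $y$ are disjoint, we have $a<\ell$, and so $|\sigma_a\cap x|=t$. It takes at least $k-t$ replacements to get from $x$ to such a facet, which gives $a\geq k-t$. On the other hand, $\sigma_a$ is a clique and $x$ and $y$ are distant, so $|\sigma_a\cap y|\leq t-1$. This gives $\ell-a\geq k-t+1$. Thus $\ell\geq2(k-t)+1$, and a path between the two leaves has length $2\ell+2\geq4(k-t+1)$.
\end{proof}

\begin{lemma}\label{lem:overlap}
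Every cover of $G$ of diameter less than $4(k-t+1)$ has overlap greater than $\lambda/m$.
\end{lemma}
\begin{proof}
Assign each facet $x$ to a cluster $C(x)$ containing $B(x)$. This cluster contains the leaf $x^*$ and all ridges of $x$. For each cluster $C$, choose a maximal family $M_C$ of pairwise disjoint facets among those assigned to $C$. By Lemma \ref{lem:far}, no two of these are distant, so $|M_C|<m$ by Lemma \ref{lem:R}.

By maximality, each facet $x$ has a vertex $v(x)$ that belongs to some member of $M_{C(x)}$. Map $x$ to the pair consisting of the ridge $x\setminus\{v(x)\}$ and the cluster $C(x)$. We claim that fewer than $m$ facets are mapped to any given pair $(\rho,C)$. Indeed, $\rho$ misses exactly one part $V_i$, a facet mapped to $(\rho,C)$ is determined by its vertex in $V_i$, and this vertex is one of the $|M_C|$ vertices of $V_i$ used by $M_C$.

It follows that there are at least $F/m>\lambda N/m$ pairs $(\rho,C)$ in which the ridge $\rho$ belongs to the cluster $C$. As there are $N$ ridges, one of them lies in more than $\lambda/m$ clusters.
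\end{proof}

We can summarize the construction in the inequality
\begin{equation}\label{eq:general}
\tau_D(n)\geq\frac{(1-p)^{k-1}\,\pi\, n^{1/k}}{84\,k\ln n}\qquad\text{for all $n\geq2$ and $2\leq D<4(k-t+1)$.}
\end{equation}
Here $\pi$ depends only on $k$, $t$ and $p$. To verify \eqref{eq:general}, note that its right-hand side is less than one if $n^{1/k}<6$. Otherwise take $q=\lfloor n^{1/k}/3\rfloor$. Then $q\geq2$ and $q\geq n^{1/k}/6$, the graph $G$ has at most $n$ vertices, and $m\leq7\ln n/\pi$. Lemma \ref{lem:overlap} now gives the inequality.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:cover}]
Take $t=1$ and $p=\frac12$. Two disjoint transversals are distant precisely when all $k(k-1)$ potential edges between them are absent. Thus $\pi=2^{-k(k-1)}$ and $(1-p)^{k-1}\pi=2^{1-k^2}$, and \eqref{eq:general} becomes the stated bound for all $D<4k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growing}]
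The assumption on $D$ implies that $(\log n)^{O(1)}=n^{o(1/D)}$. The estimate for $\chi_D(n)$ therefore follows from \eqref{eq:EN} and Theorem \ref{thm:decomp} with $k=\lfloor D/2\rfloor+1$. In the same way, the upper bound in Theorem \ref{thm:cover} gives $\tau_D(n)\leq n^{(4+o(1))/D}$.

For the remaining bound, fix $0<\varepsilon<1$ and choose
$$k=\left\lceil\frac{D}{4(1-\varepsilon)}\right\rceil,\qquad t=\lceil\varepsilon k\rceil,\qquad p=\frac{3}{\varepsilon^2k}.$$
Then $D\leq4(1-\varepsilon)k<4(k-t+1)$, and $p\leq\frac12$ once $D$ is large. Given two disjoint transversals, there are at most $4^k$ choices for the sets $x'$ and $y'$, and each choice is completely joined with probability at most $(1-p)^{t^2}\leq e^{-3k}$. Hence $\pi\geq1-4^ke^{-3k}\geq\frac12$. Moreover, $(1-p)^{k-1}\geq e^{-2pk}=e^{-6/\varepsilon^2}$. By \eqref{eq:general},
$$\tau_D(n)\geq\frac{e^{-6/\varepsilon^2}\,n^{1/k}}{168\,k\ln n}=n^{(4(1-\varepsilon)-o(1))/D}.$$
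As $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}
The count in Lemma \ref{lem:overlap} has two further consequences. First, it bounds the average overlap. Replace each ridge of $G$ by $q$ copies with the same neighbours. This does not change the distances between facets, and gives a graph on $2F+qN<2qF/\lambda$ vertices, which is still at most $(3q)^k$. In any cover of diameter less than $4(k-t+1)$ the cluster sizes now sum to at least $qF/m$, so the average vertex lies in more than $\lambda/(2m)$ clusters.

Second, it bounds padded partitions. In a partition of $G$ into sets of diameter less than $4(k-t+1)$, each ridge lies in a single part. The same map then shows that at most $mN<mF/\lambda$ facets $x$ have $B(x)$ inside one part. So for any random partition with this diameter, some ball of radius one stays uncut with probability less than $m/\lambda$.
\end{remark}

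\section{Growing clusters from a crowded vertex}\label{sec:upper}

It remains to prove the upper bound in Theorem \ref{thm:cover}. For $k=1$ we can take the balls $B(v)$ themselves as clusters. For larger $k$ it is a consequence of the following proposition, in which $B(K)=\bigcup_{v\in K}B(v)$ as before.

\begin{proposition}\label{prop:upper}
Let $k\geq2$. The vertices of any $n$-vertex graph with positive edge lengths can be partitioned into sets $K$ of diameter at most $4k-6$, such that each $B(K)$ induces a subgraph of radius at most $2k-2$, and each vertex lies in at most $4kn^{1/k}$ of the sets $B(K)$.
\end{proposition}

We follow the construction of Awerbuch and Peleg \cite{AP90}, with one change. They start each cluster from a single ball. We start from all available balls through a vertex that lies in many of them, which saves one round of growth at the cost of half a round in the radius. If there is no such vertex, the available balls already have small overlap, and can be used as they are.

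In the algorithm below, $U$ is the set of vertices not yet placed in a part, and $W\subseteq U$ is the set of those still available in the current iteration of the outer loop. For $K\subseteq W$ we write
$$K^+=\{w\in W: B(w)\cap B(K)\neq\emptyset\},$$
so that $K\subseteq K^+\subseteq W$.

\medskip
\begin{algorithm}[H]\label{algo:2}
\SetAlgoLined
\KwData{$G=(V,E)$, integer $k\geq2$}
$U\leftarrow V$\;
\While{$U\neq\emptyset$}{
    $u\leftarrow|U|$, \ $s\leftarrow u^{1/k}$, \ $W\leftarrow U$\;
    \While{$\exists$ a vertex $y\in V$ with $|B(y)\cap W|\geq s$}{
        $K\leftarrow B(y)\cap W$\;
        \lWhile{$|K^+|>s|K|$}{$K\leftarrow K^+$}
        Output the part $K$\;
        $U\leftarrow U\setminus K$, \ $W\leftarrow W\setminus K^+$\;
    }
    \If{$|W|>u/2$}{
        Output the part $\{w\}$ for every $w\in W$\;
        $U\leftarrow U\setminus W$\;
    }
}
\caption{Ball growing from a crowded vertex}
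\end{algorithm}
\medskip

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We first check the diameters. The parts $\{w\}$ clearly have the required properties, so consider a part $K$ grown from a vertex $y$. It starts with at least $s$ elements, and each replacement of $K$ by $K^+$ multiplies its size by more than $s$. As $|K|\leq u=s^k$, there are at most $k-2$ replacements.

A shortest path from a vertex $v$ to a point of $B(v)$ stays inside $B(v)$. So each initial element of $K$ is joined to $y$ by a path of length at most $1$ inside $B(K)$, and each element added in a replacement is joined to an earlier element by a path of length at most $2$ inside $B(K)$. Thus all of $K$ is within distance $1+2(k-2)=2k-3$ of $y$ in the subgraph induced by $B(K)$, and all of $B(K)$ is within distance $2k-2$. This proves both bounds.

Next, consider one iteration of the outer loop. Let $u'$ be the size of $U$ when it ends, and put $s'=(u')^{1/k}$. By concavity,
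\begin{equation}\label{eq:concave}
s-s'\geq\frac{s}{ku}(u-u').
\end{equation}
The sets $B(K)$ of the parts grown in this iteration are pairwise disjoint, since all $w$ for which $B(w)$ meets $B(K)$ leave $W$ when $K$ is output. There are now two cases, according to the size of $W$ once no more parts can be grown.

If $|W|\leq u/2$, then no singleton parts are added at the end, and the iteration contributes at most $1$ to the overlap at any vertex. At least $u/2$ vertices have left $W$, and each output part satisfies $|K|\geq|K^+|/s$. Hence $u-u'\geq u/(2s)$, and \eqref{eq:concave} gives $s-s'\geq1/(2k)$.

If $|W|>u/2$, then $u-u'>u/2$, and \eqref{eq:concave} gives $s-s'\geq s/(2k)$. Every vertex $y$ satisfies $|B(y)\cap W|<s$, which says that $y$ lies in fewer than $s$ of the balls $B(w)$ with $w\in W$. So the iteration contributes at most $1+s\leq2s$ to the overlap at any vertex.

In both cases $U$ shrinks, and the contribution is at most $4k(s-s')$. The algorithm therefore terminates, and summing over all iterations bounds the overlap by $4kn^{1/k}$.
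\end{proof}

The sets $B(K)$ form a cover of diameter at most $4k-4$, which completes the proof of Theorem \ref{thm:cover}.

\begin{remark}
Two questions are left open. For fixed $D$, our bounds differ by a factor of order $\log^2n$ for decompositions and $\log n$ for covers, and we do not know the correct powers of the logarithm. Also, Theorem \ref{thm:growing} says nothing about diameters of order $\log n/\log\log n$ and above. There the number of colours and the overlap are polylogarithmic in $n$, and the losses in the Ramsey arguments are no longer negligible.
\end{remark}

\end{document}
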